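\documentclass[a4paper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Od}{\mathrm{O}(\R^d)}
\newcommand{\diam}{\operatorname{diam}}

\title{Large copies of spherical configurations\\ in sets of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge2$ and let $P\subset\R^d$ be finite. We show that every set of positive upper density in $\R^d$ contains congruent copies of all large dilates of $P$ if and only if $P$ lies on a sphere. This is the converse of a theorem of Graham, and for triangles in the plane it proves a conjecture of Castro-Silva. We also determine the configurations whose large dilates impose a constraint that is asymptotically independent of all constraints at smaller scales: they are the affinely independent ones, with the exception of triangles in the plane. Both results follow from the fact that Gowers norms control the number of congruent copies of any finite configuration.
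\end{abstract}

\section{Introduction}

This paper is concerned with two questions about a finite configuration $P\subset\R^d$. Must a set of positive density contain congruent copies of all large dilates of $P$? And how does the cost of forbidding a large dilate of $P$ combine with the cost of constraints at smaller scales?

We assume throughout that $d\ge2$ and that all sets are measurable. Let $Q(0,R)$ be the cube of side $R$ centered at the origin. The \emph{upper density} of $A\subseteq\R^d$ is $\limsup_{R\to\infty}R^{-d}\operatorname{vol}(A\cap Q(0,R))$. We say that $A$ \emph{avoids} $P$ if it contains no congruent copy of $P$. The \emph{independence density} $\m(\cF)$ of a family $\cF$ of configurations is the supremum of the upper densities of sets avoiding every member of $\cF$.

Furstenberg, Katznelson and Weiss~\cite{FKW} answered the first question positively for two points in the plane. Bourgain~\cite{Bourgain} did so for \emph{admissible} configurations, which consist of at most $d$ affinely independent points. In the other direction, Graham~\cite{Graham} proved that the answer is negative unless $P$ is \emph{spherical}, that is, contained in a sphere.

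Later positive results, such as those of Lyall and Magyar~\cite{LM18,LM22} on products of simplices and of Durcik and Kova\v{c}~\cite{DK} on boxes, concern special configurations in spaces of larger dimension than they span. Ziegler~\cite{Ziegler} treated all $P$, but with $A$ replaced by an arbitrarily small neighborhood of $A$. See also \cite{LMP} for spherical configurations over finite fields, and \cite{KS} for recent density thresholds for general configurations. To our knowledge the question was open for every spherical $P$ which spans $\R^d$; the case of a triangle in the plane is Conjecture~1 of Castro-Silva~\cite{CS}. We show that Graham's obstruction is the only one.

\begin{thm}[Large dilates]\label{thm:large}
For a finite configuration $P\subset\R^d$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $P$ is spherical;
\item[$(ii)$] every set of positive upper density in $\R^d$ contains a congruent copy of $tP$ for all sufficiently large $t$;
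\item[$(iii)$] $\m(t_1P,\dots,t_nP)\to0$ as $n\to\infty$, for every unbounded sequence of positive numbers $t_i$.
\end{itemize}
\end{thm}

The second question was answered for two-point configurations by Bukh~\cite{Bukh}. The main theorem of~\cite{CS} extends his result: if $P_1,\dots,P_n$ are admissible, then
\begin{equation}\label{eq:indep}
\m(t_1P_1,\dots,t_nP_n)\to\prod_{i=1}^n\m(P_i)\qquad\text{as }t_2/t_1,\dots,t_n/t_{n-1}\to\infty.
\end{equation}
Its proof rests on a Counting Lemma, whose qualitative content is the weak$^*$ continuity of the \emph{counting function}. For $P=\{v_1,\dots,v_k\}$ this function is $I_P(f):=I_P(f,\dots,f)$, where
$$I_P(f_1,\dots,f_k):=\int_{\R^d}\int_{\Od}\prod_{j=1}^kf_j(x+Tv_j)\,d\mu(T)\,dx$$
and $\mu$ is the Haar probability measure. It is conjectured in~\cite{CS} that both \eqref{eq:indep} and the Counting Lemma extend to $d+1$ affinely independent points. We prove this for $d\ge3$, as part of a classification which also shows that the conjectured Counting Lemma is false for $d=2$.

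\begin{thm}[Asymptotic independence]\label{thm:indep}
For a finite configuration $P\subset\R^d$ with at least two points the following are equivalent:
\begin{itemize}
\item[$(i)$] $P$ is affinely independent and $(d,|P|)\ne(2,3)$;
\item[$(ii)$] $I_P$ is weak$^*$ continuous on the unit ball of $L^\infty(Q(0,R))$ for every $R$;
\item[$(iii)$] $\m(\cF,tP)\to\m(\cF)\,\m(P)$ as $t\to\infty$, for every finite family $\cF$ of configurations.
\end{itemize}
Moreover, \eqref{eq:indep} holds whenever $P_1$ is arbitrary and $P_2,\dots,P_n$ satisfy $(i)$.
\end{thm}

Behind both theorems is a substitute for the Counting Lemma which needs no hypothesis on $P$. Write $\Delta_hf(x)=f(x+h)\overline{f(x)}$, and recall that the \emph{Gowers norms} are given by $\|f\|_{U^s}^{2^s}=\iint\Delta_{h_1}\cdots\Delta_{h_s}f(x)\,dx\,dh$.

\begin{thm}[Control by Gowers norms]\label{thm:control}
For every finite $P\subset\R^d$ and all $R,\varepsilon>0$ there are $s\ge2$ and $\eta>0$ such that the following holds: if $f_1,\dots,f_k$ are bounded by $1$ and supported in $Q(0,R)$, and $\|f_j\|_{U^s}\le\eta$ for some $j$, then $|I_P(f_1,\dots,f_k)|\le\varepsilon$.
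\end{thm}

\subsection{Outline of the paper}

Section~\ref{sec:tools} collects tools from higher-order Fourier analysis. They are variants of known results, and we name the source of each as it appears.

Theorem~\ref{thm:control} is proved in Sections~\ref{sec:scale}--\ref{sec:all}. For each scale $r$ we project the functions $f_j$ onto those which are nilsequences on cubes of side $r$. We then show that $I_P$ does not change as $r$ grows from a tiny value to $1$. It cannot drift, because its increments are of higher order than those of the energy of the projections. It cannot jump, because functions which are structured at scale $r$ satisfy a Gowers-type estimate at that scale, with constants that do not depend on $r$ or on their complexity.

Section~\ref{sec:cont} uses this to reduce continuity properties of $I_P$ to linear relations among polynomials. In particular, $I_{tP}$ turns out to be equicontinuous in $t$ when $P$ is spherical. Section~\ref{sec:results} deduces Theorems~\ref{thm:large} and~\ref{thm:indep}, and Section~\ref{sec:final} lists what remains open.

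\subsection{Some remarks on notation}

A set is identified with its indicator function. We view $\C$ as the span of the first two basis vectors $e_1,e_2$ of $\R^d$, and let $O_\theta$ act as $e^{i\theta}$ on $\C$ and trivially on $\C^\perp$. The quantity $I_P$ is unchanged by rigid motions of $P$, and $|I_P(f_1,\dots,f_k)|\le\|f_j\|_1\prod_{i\ne j}\|f_i\|_\infty$. We assume $k\ge2$, the case $k=1$ being trivial.

As in~\cite{GTZ12}, we work in a nonstandard ultrapower, and we omit the stars. A number is \emph{limited} if it is bounded by a standard one, and $a\approx b$ means that $a-b$ is infinitesimal. In Sections~\ref{sec:tools} and~\ref{sec:scale}--\ref{sec:cont}, functions denoted by $f$ are internal, bounded by a standard constant and supported in a standard ball, and `almost every' refers to Loeb measure. We pass freely between such functions and their standard parts, which are the bounded Loeb measurable functions supported in a standard ball. We call $f$ \emph{uniform} if $\|f\|_{U^s}\approx0$ for all standard $s$. Thus Theorem~\ref{thm:control} says that $I_P\approx0$ whenever one of its arguments is uniform.

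Nilpotent Lie groups $N$ are standard, connected and simply connected. The lower central series of the Lie algebra is $\fn=\fn_{(1)}\supseteq\fn_{(2)}\supseteq\cdots$. A lattice $\Gamma\subset N$ gives $\fn$ a rational structure, and a \emph{rational subgroup} is a connected subgroup with rational Lie algebra. A \emph{character} is a continuous homomorphism $\eta:N\to\R$ with $\eta(\Gamma)\subseteq\Z$; we also regard it as a linear form on $\fn$. Polynomials have standard degree but arbitrary hyperreal coefficients. A map $g$ into $N$ is polynomial of degree $D$ if $\log g$ is. A \emph{nilsequence} is a map $x\mapsto F(g(x)\Gamma)$, with $g$ polynomial and $F$ a standard continuous function on $N/\Gamma$.

\section{Uniformity and nilsequences}\label{sec:tools}

\subsection{Cauchy--Schwarz estimates}

We first recall the generalized von Neumann inequality. If $f$ is uniform and $c_1,\dots,c_l$ are limited, non-infinitesimal reals, then
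\begin{equation}\label{eq:vN}
\iint f(x)f_0(y)\prod_{i=1}^lf_i(x+c_iy)\,dx\,dy\approx0.
\end{equation}
Indeed, one Cauchy--Schwarz inequality along the shifts $(h,-h/c_i)$ removes $f_i$, and one along $(h,0)$ removes $f_0$.

For non-zero vectors $b_1,\dots,b_l$, put
$$[f]_{b_1,\dots,b_l}:=\int_{\R^l}\bigg|\int\Delta_{h_1b_1}\cdots\Delta_{h_lb_l}f(x)\,dx\bigg|\,dh,$$
and write $[f]^{(s)}_{b_1,\dots,b_l}$ when each vector is repeated $s$ times. The next lemma is a standard statement which we shall apply by transfer. Its proof is Bergelson's PET induction~\cite{Bergelson}, in the nilpotent form due to Leibman~\cite{Leibman}.

\begin{lem}[PET estimate]\label{lem:PET}
Given $m,l,c,D,R\ge1$, there are $s$ and $C$ such that the following holds. Let $X_1,\dots,X_l\in\R^m$ have lengths in $[1/R,R]$. Let $H$ be nilpotent of step at most $c$, acting on a probability space $(Y,\nu)$ and preserving $\nu$, and let $u_j:\R^m\to H$ be polynomial of degree at most $D$. Suppose that $|W|,|F_j|\le1$, that $W$ is supported in the ball of radius $R$, and that $F_j(p+hX_j,y)=F_j(p,y)$ for all $h\in\R$. Then
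$$\bigg|\int_{\R^m}W(p)\int_Y\prod_{j=1}^lF_j(p,u_j(p)y)\,d\nu(y)\,dp\bigg|^{2^{sl}}\le C\,[W]^{(s)}_{X_1,\dots,X_l}.$$
\end{lem}

\begin{proof}
Consider the maps $u$ such that $\log u$ has degree at most $Di$ modulo $\fh_{(i+1)}$ for each $i$. By the Baker--Campbell--Hausdorff formula they form a group, which is invariant under shifts. A \emph{system} is a finite list of factors $F(p,u(p)y)$, with $u$ in this group and $F$ bounded by $1$ and invariant along some $X_j$. Absorbing constants into $F$, we always normalize $u(0)$ to be the identity.

For non-trivial $u$, let $i$ be maximal with $\log u\in\fh_{(i)}$. Let $a$ be the degree of $\log u$ modulo $\fh_{(i+1)}$, and call its homogeneous part of degree $a$ the \emph{leading term}. The \emph{level} of $u$ is $(-i,a)$, and the finitely many levels are ordered lexicographically. The \emph{weight} of a system lists the number of distinct leading terms at each level. Weights are well-ordered lexicographically, starting from the highest level.

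Apply Cauchy--Schwarz once along each of $X_1,\dots,X_l$. The step along $X_j$ removes the factors which have trivial $u$ and are invariant along $X_j$. It doubles the others, the new polynomials $u(hX_j)^{-1}u(p+hX_j)$ having the same level and leading term as $u$. So the $2^l$-th power of the integral is bounded by a constant times an average of absolute values of similar integrals. In these $W$ is replaced by $\Delta_{h_1X_1}\cdots\Delta_{h_lX_l}W$, the weight is unchanged, and no trivial $u$ remains.

If the new system is not empty, choose $u_*$ of lowest level and substitute $y\mapsto u_*(p)^{-1}y$. This replaces each $u$ by $uu_*^{-1}$. Leading terms of higher level are unchanged, and at the level of $u_*$ their number drops by one. Hence the weight decreases.

Such a round multiplies the number of factors by at most $2^l$, so it can lead to only finitely many weights. By induction on the weight, the system is empty after a number $s$ of rounds depending only on $l,c,D$. H\"older's inequality finishes the proof.
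\end{proof}

The following is a simple case of the concatenation phenomenon of Tao and Ziegler~\cite{TZ}.

\begin{lem}[Random directions]\label{lem:concat}
If $f$ is uniform on $\R^d$ and $b_1,\dots,b_l\in\C$ are standard and non-zero, then $\int[f]_{Tb_1,\dots,Tb_l}\,d\mu(T)\approx0$.
\end{lem}

\begin{proof}
For $\epsilon\in\{0,1\}^l$ let $w_\epsilon=\sum_i\epsilon_ih_ib_i$. For almost every $h$, no $w_\epsilon$ with $\epsilon\ne0$ is infinitesimal. Substituting $h\mapsto\lambda h$ and averaging over $\lambda$, we see that it suffices to show, for such $h$, that
$$\int_1^2\int\bigg|\int f(x)\prod_{\epsilon\ne0}f_\epsilon(x+\lambda Tw_\epsilon)\,dx\bigg|\,d\mu(T)\,d\lambda\approx0,$$
where each $f_\epsilon$ is $f$ or $\overline f$. If all $b_i$ equal $e_1$, this follows from \eqref{eq:vN} with $y=\lambda Te_1$, the function $f_0$ accounting for the absolute value and the density of $y$.

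In general, replace $T$ by $TO_\theta$, average over $\theta$ and put $\zeta=\lambda e^{i\theta}$. For fixed $T$ we obtain an integral of $f(x)f_0(\zeta)\prod f_\epsilon(x+T(\zeta w_\epsilon))$ over $x\in\R^d$ and $\zeta$ in an annulus. Here $f_0$ is invariant along $(Te_1,0)$, and the factor $f_\epsilon$ is invariant along $(Te_1,-1/w_\epsilon)$. By Lemma~\ref{lem:PET} with $H$ trivial, a power of this integral is at most $C[f]_{Te_1,\dots,Te_1}$. We are back in the first case.
\end{proof}

\subsection{The inverse theorem on $\R^d$}

The inverse theorem of Green, Tao and Ziegler~\cite{GTZ12} and its converse~\cite{GTZ11} state the following. A bounded internal sequence on $\{1,\dots,M\}$, with $M$ unlimited, has infinitesimal $U^s[M]$ norm for all standard $s$ if and only if it has infinitesimal correlation with every nilsequence. We transfer this to $\R^d$ by a suspension, as Tao~\cite{Tao} did for the line.

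\begin{lem}[Inverse theorem]\label{lem:inverse}
A function $f$ on $\R^d$ is uniform if and only if $\int f\psi\approx0$ for every nilsequence $\psi$.
\end{lem}

\begin{proof}
Suppose $\int f\psi\not\approx0$, and fix an unlimited $M$. For a non-null set of pairs $(x,y)$ with $y\in[1,2]^d$, the sequence $m\mapsto f(x+my/M)$, $m\le M$, correlates with $m\mapsto\psi(x+my/M)$. It therefore has non-infinitesimal $U^s[M]$ norm, for a fixed $s$. Expanding this norm and integrating in $(x,y)$ gives an average, over $h\in\Z^s\cap[-M,M]^s$, of integrals as in \eqref{eq:vN} with coefficients $\epsilon\cdot h/M$, $\epsilon\in\{0,1\}^s\setminus\{0\}$. For almost every $h$ none of these is infinitesimal, so $f$ is not uniform.

Now suppose that $f$ is not uniform. Take $M$ so large that replacing $f$ by its averages on the cells of $M^{-1}\Z^d$ changes it infinitesimally in $L^1$, and that the resulting function on a box in $\Z^d$ has a non-infinitesimal normalized Gowers norm. For a large standard $C$, the map $m\mapsto\sum_im_i(CM)^{i-1}$ is a Freiman isomorphism from the box onto a dense subset of an interval. Hence $f$ correlates with $F(g(\lfloor Mx\rfloor)\Gamma)$ for some nilsequence. Since $f$ is now constant on cells, we may multiply this by $\chi(\{Mx\})$, where $\chi\ge0$ is a standard bump function supported in $(0,1)^d$.

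The product is a nilsequence. To see this, choose a rational filtration of $N$ to which $g$ is adapted, and let $G$ be the group of all polynomial maps $\R^d\to N$ adapted to it. Form the nilpotent group $G\rtimes\R^d$, with $\R^d$ acting by shifts. It has the lattice $\{a\in G:a(\Z^d)\subseteq\Gamma\}\rtimes\Z^d$. The formula $(a,u)\mapsto\chi(u)F(a(-u)\Gamma)$, for $u\in[0,1)^d$, defines a continuous function on the quotient. Its value at $(g(\cdot+x),x)$ is $\chi(\{x\})F(g(\lfloor x\rfloor)\Gamma)$.
\end{proof}

In particular, uniformity is preserved by sums, translations and restriction to boxes.

\subsection{Equidistribution}

We need orbits parametrized by two kinds of domain $U$, each with an algebra of \emph{regular} functions:
\begin{itemize}
\item[-] $U=\R^d\times\R$, with the polynomials in $(x,\tau)$ divided by standard powers of $1+r^2\tau^2/4$, where $r\approx0$ is fixed;
\item[-] $U=\R^d$, or $U=\R^d\times O$ for a component $O$ of $\Od$, with the restrictions of polynomials.
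\end{itemize}
These algebras are preserved by the coordinate derivatives and by the left-invariant vector fields on $O$, all of which preserve volume. Every non-zero regular function is $\lambda$ times a function which is infinitesimally close, on standard compact sets, to a non-zero standard analytic function. We call it \emph{bounded} if $\lambda$ is limited; this amounts to having limited coefficients. Derivatives of bounded functions are bounded.

A map $g:U\to N$ is regular, or bounded, if $\log g$ is. A regular map is \emph{irrational} in $N$ if there is no non-zero character $\eta$ for which $\eta\circ g$ is the sum of a constant and a bounded function. This property is unaffected by multiplying $g$ by a bounded regular map into $N$.

The next proof follows the invariance method of Shah~\cite{Shah}; see \cite{GT,KSS} for related results.

\begin{lem}[Equidistribution]\label{lem:equi}
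If $g$ is irrational in $N$, then for all standard $F\in C_c(U\times N/\Gamma)$ we have
$$\int_UF(p,g(p)\Gamma)\,dp\approx\int_U\int_{N/\Gamma}F(p,y)\,dy\,dp.$$
\end{lem}

\begin{proof}
We induct on $\dim N$, the trivial group being the base case. The standard part of the left side defines a measure $\int\delta_p\otimes m_p\,dp$. By induction, for almost every $p$ the measure $m_p$ projects to Haar measure on $N/Z\Gamma$ for each of the countably many non-trivial central rational subgroups $Z$.

By irrationality, the regular map $(\partial g)g^{-1}:U\to\fn$ is unbounded for one of our vector fields $\partial$. Write it as an unlimited $\lambda$ times a map close to a non-zero standard analytic map $v$. Flowing along $\partial$ for time $h/\lambda$, with $h$ standard, moves $p$ infinitesimally and multiplies $g(p)$ on the left by $\exp(hv(p))$, up to an infinitesimal error. So for almost every $p$ the measure $m_p$ is invariant under the flow generated by $v=v(p)\ne0$. Fix such a $p$.

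Let $H$ be the smallest normal rational subgroup with $v\in\fh$. For $a\in N$, let $H_a\subseteq H$ be the smallest rational subgroup whose Lie algebra contains $\mathrm{Ad}(a^{-1})v$. A nilflow is uniquely ergodic if no non-zero character annihilates its generator~\cite{AGH}, so the orbit of $a\Gamma$ equidistributes in $aH_a\Gamma$.

For each rational subalgebra $\fh'\subsetneq\fh$, the condition $\mathrm{Ad}(a^{-1})v\in\fh'$ defines a proper algebraic subset of $N$. Otherwise $v$ would lie in the largest ideal of $\fn$ contained in $\fh'$, and this ideal is rational. Thus $\{a:H_a\ne H\}$ is Haar-null. It is invariant under $\Gamma$ and under the center of $N$, so its image is $m_p$-null as well. Averaging along orbits shows that $m_p$ is $H$-invariant. As $H$ contains a non-trivial central rational subgroup, $m_p$ is Haar measure.
\end{proof}

Every regular $g$ has a \emph{factorization} in the manner of~\cite{GT}. Multiply $g$ on the right by an element of $\Gamma$ so that it is limited at a standard base point. If it is not irrational, then $\eta\circ g$ is bounded for some non-zero character $\eta$. Choose a rational $w\in\fn$ with $\eta(w)=1$; then $\exp(-\eta(g)w)g$ takes values in $\ker\eta$. Iterating, we obtain $g=\cE g'$, with $\cE$ bounded and regular and $g'$ irrational in a rational subgroup.

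Consequently, on standard compact sets every nilsequence is infinitesimally close to one in \emph{normal form}: $F(x,g(x)\Gamma)$, with $F$ standard and continuous, $g$ an irrational polynomial and $g(0)$ limited. In rational coordinates, the coefficients of $g$ are obtained from the original ones by field operations and integer parts.

\section{Configurations in Euclidean space}

\subsection{Structure at a given scale}\label{sec:scale}

Let $n\ge0$ be a hyperinteger and put $r=2^{-n}$. Let $\cA_n$ consist of the internal maps which equal $F(g_Q(x)\Gamma)$ on each dyadic cube $Q$ of side $r$, where $N$, $\Gamma$, $F$ and a bound on the degree are standard and independent of $Q$. Let $\cZ_n$ be the $\sigma$-algebra generated by their standard parts, taken modulo null sets, and let $E_n$ be the conditional expectation onto it.

The class $\cA_n$ is closed under applying continuous functions of several variables. So every $\cZ_n$-measurable $f$ is an $L^1$-limit of elements of $\cA_n$ obeying the same bound. The $\cZ_n$ increase with $n$, and by the Lebesgue differentiation theorem any given $f$ is $\cZ_n$-measurable for large enough $n$. Moreover,
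\begin{equation}\label{eq:succ}
\cZ_{n+1}=\cZ_n,\quad\text{and $\cZ_n$ is invariant under limited translations.}
\end{equation}
Indeed, an element of $\cA_{n+1}$, or a translate of an element of $\cA_n$, agrees with one of $2^d$ elements of $\cA_n$ according to the position of $2^nx$ modulo $\Z^d$, and this position is $\cZ_n$-measurable.

Write $f^{x}(z):=f(x+rz)\,[0,1]^d(z)$ for the part of $f$ seen near $x$ at scale $r$.

\begin{lem}\label{lem:local}
We have $E_nf=0$ if and only if $f^x$ is uniform for almost every $x$. Also, $E_0f=0$ if and only if $f$ is uniform.
\end{lem}

\begin{proof}
Suppose $f^x$ is not uniform for a non-null set of $x$. Since $x+[0,r]^d$ meets at most $2^d$ dyadic cubes, the same is then true on a non-null set of dyadic cubes. There are countably many nilmanifolds, and $C(N/\Gamma)$ is separable. By Lemma~\ref{lem:inverse} there is thus an internal non-null set of cubes on which $f$ correlates, with a fixed lower bound and nearly the same phase, with nilsequences having the same $N$, $\Gamma$, $F$ and degree. These assemble into an element of $\cA_n$, so $E_nf\ne0$.

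Conversely, if almost every $f^x$ is uniform and $\psi\in\cA_n$, then Lemma~\ref{lem:inverse} gives $\int f\psi=\iint f^x(z)\psi(x+rz)\,dz\,dx\approx0$. The last assertion is immediate from Lemma~\ref{lem:inverse}.
\end{proof}

\begin{lem}[Two unstructured functions]\label{lem:two}
If $E_nf_1=0$ and $f_3,\dots,f_k$ are $\cZ_n$-measurable, then $I_P(f_1,\dots,f_k)\approx0$.
\end{lem}

\begin{proof}
Assume $v_1=0$ and put $G_T(x)=f_1(x)f_2(x+Tv_2)$. By \eqref{eq:succ}, the product $\prod_{j\ge3}f_j(x+Tv_j)$ is $\cZ_n$-measurable for each $T$. It therefore suffices to show that $E_nG_T=0$ for almost every $T$.

Fix $s$. For $h=(h_1,\dots,h_s)$, let $\phi_h=\Delta_{rh_1}\cdots\Delta_{rh_s}f_1$, and let $w(h)$ be the volume of the box $\{z:z+\epsilon\cdot h\in[0,1]^d\text{ for all }\epsilon\in\{0,1\}^s\}$. If $\sigma$ is the uniform probability measure on the sphere of radius $\|v_2\|$, then expanding the norm and using Cauchy--Schwarz gives
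$$\iint\|G_T^x\|_{U^s}^{2^s}\,dx\,d\mu(T)\le C\int w(h)\|\sigma*\phi_h\|_2\,dh.$$
By Lemma~\ref{lem:local} and the recursion for Gowers norms, $\Delta_{h_1}\cdots\Delta_{h_s}f_1^x$ is uniform for almost every $(x,h)$. So for almost every $h$ and all $\xi$,
$$w(h)\widehat{\phi_h}(\xi)=\iint\Delta_{h_1}\cdots\Delta_{h_s}f_1^x(z)\,e^{-2\pi i\xi\cdot(x+rz)}\,dz\,dx\approx0.$$
Since $\widehat\sigma$ vanishes at infinity, Plancherel's theorem gives $w(h)\|\sigma*\phi_h\|_2\approx0$. Now apply Lemma~\ref{lem:local} to $G_T$.
\end{proof}

\subsection{Counting structured functions}\label{sec:count}

In this subsection $n$ is unlimited, so that $r\approx0$. Move $P$ so that $v_1=0$ and the projections $a_j$ of the points $v_j$ to $\C$ are distinct, and put $b_j=ia_j$. For a given $T\in\Od$ we consider small rotations through the angle $\theta=2\arctan(r\tau/2)$. Measured at scale $r$, they displace the points by
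$$\gamma_j(\tau):=\frac{T(O_\theta v_j-v_j)}{r}=T\Big(\frac{i\tau a_j}{1-ir\tau/2}\Big)\approx\tau Tb_j.$$
These maps are regular and bounded.

Let $\F$ be a countable field of hyperreals containing $r$ and the coordinates of $P$. Call $T$ \emph{generic} over $\F$ if every polynomial in the matrix entries, with coefficients in $\F$, which is limited at $T$ is bounded on the component of $T$. Almost every $T$ is generic, because a non-zero analytic function vanishes only on a null set.

\begin{lem}[Elimination]\label{lem:elim}
Let $w_1,\dots,w_k$ be real polynomials on $\R^d$ such that $\sum_jw_j(x+\gamma_j(\tau))$ is bounded. Suppose $T$ is generic over a field containing the coefficients of $w_{j_0}$. Then the derivatives of $w_{j_0}$ of order $3^k$ are bounded. If at most two of the $w_j$ are non-zero, then its first derivatives are bounded.
\end{lem}

\begin{proof}
Substituting $x\mapsto x-\gamma_{j_0}(\tau)$ replaces $a_j$ by $a_j-a_{j_0}$, so we may assume $j_0=1$ and $a_1=0$. Put $\partial_T=\frac12(Te_1-iTe_2)\cdot\nabla_x$, and note that $\partial_{TO_\theta}=e^{i\theta}\partial_T$. Since $r\partial_\theta=(1+r^2\tau^2/4)\partial_\tau$, the operators
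$$X_j:=r\partial_\theta-T(e^{i\theta}b_j)\cdot\nabla_x=r\partial_\theta-b_je^{i\theta}\partial_T-\overline{b_j}e^{-i\theta}\overline{\partial_T}$$
preserve boundedness, and $X_j$ annihilates functions of $x+\gamma_j(\tau)$. If only $w_1$ and $w_j$ are non-zero, it follows that $Tb_j\cdot\nabla w_1$ is bounded. By genericity so is $\nabla w_1$.

In general, consider the sums $\sum_{|l|\le m}e^{il\theta}\psi_l(x+\gamma_j(\tau))$. Any $X_{j'}$ maps such a sum to another one with $m$ increased by one, and $\prod_{|l|\le m}(X_j-ilr)$ annihilates it. Starting from $\mathcal L_1=1$ and $m_1=0$, define
$$\mathcal L_j=\prod_{|l|\le m_{j-1}}(X_j-ilr)\,\mathcal L_{j-1},\qquad m_j=3m_{j-1}+1.$$
The operator $\mathcal L_k$ has order $m=m_k<3^k/2$ and annihilates all the terms with $j\ge2$. Hence $\mathcal L_kw_1$ is bounded.

We have $\mathcal L_kw_1=q(e^{i\theta}\partial_T,e^{-i\theta}\overline{\partial_T})w_1$, where $q$ is a polynomial of degree $m$ with coefficients in $\F[i]$. The coefficient of the $m$-th power of its first variable is a product of factors $-b_j$, so it is standard and non-zero. Setting $\theta=0$ and using genericity, we find that $q(\partial_{T'},\overline{\partial_{T'}})w_1$ is bounded for all $T'$ in the component of $T$. Replace $T'$ by $T'O_\varphi$ and take the $m$-th Fourier coefficient in $\varphi$. This shows that $\partial_{T'}^mw_1$ is bounded, and so is its conjugate. Therefore $(T'e_1\cdot\nabla)^{2m}w_1=(\partial_{T'}+\overline{\partial_{T'}})^{2m}w_1$ is bounded. As $T'e_1$ is an arbitrary unit vector, the lemma follows.
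\end{proof}

We come to the central estimate. What matters is that its constants do not depend on $n$, or on the nilmanifolds needed to approximate the functions.

\begin{lem}[Local Counting Lemma]\label{lem:main}
There are standard $s$ and $C$, depending only on $P$ and $R$, such that the following holds for all unlimited $n$. If $f_1,\dots,f_k$ are $\cZ_n$-measurable, bounded by $1$ and supported in $Q(0,R)$, then up to an infinitesimal error
$$|I_P(f_1,\dots,f_k)|^{2^{s(k-1)}}\le C\cN_n(f_1),\quad\text{where }\ \cN_n(f):=\iint[f^{x}]^{(s)}_{Tb_2,\dots,Tb_k}\,d\mu(T)\,dx.$$
\end{lem}

\begin{proof}
\emph{Step 1: localization.}
Given $(x_0,T)$, put $x_j=x_0+Tv_j$ and $\phi_j(z)=f_j(x_j+rz)$. By invariance of the measures, $I_P=\iint J\,d\mu(T)\,dx_0$, where
$$J:=\int_{[0,1]^{d+1}}\prod_{j=1}^k\phi_j(x+\gamma_j(\tau))\,dx\,d\tau.$$
Fix a large standard $M$. Both $I_P$ and $\cN_n$ are Lipschitz in $L^1$, so by \eqref{eq:succ} we may assume $f_j\in\cA_{n-M}$. Outside a set of pairs $(x_0,T)$ of measure $O(2^{-M})$, each $\phi_j$ is a single nilsequence on the standard ball where it is evaluated, and its polynomial depends only on $x_j$.

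Let $\F_j$ be the smallest field which is closed under integer parts and contains $r$, the coordinates of $P$ and the coefficients of this polynomial. Its elements are values of countably many internal functions of $x_j$. The map $(x_0,T)\mapsto(x_j,T)$ preserves measure, so for almost every $(x_0,T)$ the matrix $T$ is generic over each $\F_j$. Fix such a pair. By H\"older's inequality, and since $M$ is arbitrary, it suffices to prove that, up to an infinitesimal,
\begin{equation}\label{eq:patch}
|J|^{2^{s(k-1)}}\le C\,[f_1^{x_0}]^{(s)}_{Tb_2,\dots,Tb_k}.
\end{equation}

Write $\phi_j(z)\approx F_j(z,g_j(z)\Gamma_j)$ in normal form, where $|F_j|\le1$ and $g_j:\R^d\to N_j$ has coefficients in $\F_j$. Let $N=\prod N_j$ and $\Gamma=\prod\Gamma_j$. Factorize
$$\g(x,\tau):=\big(g_j(x+\gamma_j(\tau))\big)_{j\le k}=\cE\g',$$
with $\cE$ bounded and $\g'$ irrational in a rational subgroup $L\subseteq N$.

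\emph{Step 2: bounding the nilpotency step.}
For $i\ne j$, the group $L$ projects onto $N_i\times N_j$. Otherwise a non-zero character $(\eta_i,\eta_j)$ would vanish on the projection, and $\eta_i(g_i(x+\gamma_i))+\eta_j(g_j(x+\gamma_j))$ would be bounded. By Lemma~\ref{lem:elim}, this contradicts the irrationality of $g_i$ or $g_j$.

We now use a commutator argument familiar from the theory of joinings. Fix $j$. For each $i\ne j$, the elements of $\fl$ with vanishing $i$-th component form an ideal which projects onto $\fn_j$. The iterated bracket of these $k-1$ ideals lies in all of them, hence in $\fn_j$, and so it equals $(\fn_j)_{(k-1)}$. Therefore $\fn_{(k-1)}\subseteq\fl$.

\emph{Step 3: bounding the degree.}
Put $\fl_m=\fl+\fn_{(m)}$, so that $\fl_1=\fn$, $\fl_{k-1}=\fl$ and $[\fl_m,\fl_m]\subseteq\fl_{m+1}$. For $m\le k-2$, let $\rho_m$ be a rational projection of $\fl_m$ onto a complement of $\fl_{m+1}$, with kernel $\fl_{m+1}$. Then $\rho_m\circ\log$ is a homomorphism on $\exp\fl_m$ with kernel $\exp\fl_{m+1}$. For $a\in N$, define recursively
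$$q_m(a)=\rho_m\log\big(\exp(-q_{m-1}(a))\cdots\exp(-q_1(a))\,a\big).$$
Then $a\in\exp q_1(a)\cdots\exp q_{k-2}(a)\,L$, and $q_m(aa')=q_m(a)+\rho_m\log a'$ whenever $\log a'\in\fl_m$. Since $\rho_m$ annihilates $\fn_{(k-1)}$, the map $q_m$ is a polynomial in $\log a$ of degree $O_k(1)$.

Let $\fk_j^m=\fn_j\cap\fl_m$. As $\fl$ projects onto $\fn_j$, we have $[\fn_j,\fk_j^m]=[\fl,\fk_j^m]\subseteq\fk_j^{m+1}$. We claim that, for each $m\le k-1$, we can multiply each $g_j$ on the left by a bounded polynomial map so that
\begin{equation}\label{eq:degree}
\log g_j=u_j+w_j,\qquad\deg u_j=O_k(1),\qquad w_j\text{ takes values in }\fk_j^m,
\end{equation}
with all coefficients in $\F_j$. The bounded factors are absorbed into $F_j$ and $\cE$; they affect neither $\g'$ nor the irrationality of $g_j$.

For $m=1$ take $u_j=0$. Suppose \eqref{eq:degree} holds for some $m\le k-2$. Then $g_j=\exp(u_j)\exp(w_j')$ with $w_j'\equiv w_j$ modulo $\fk_j^{m+1}$, and so
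$$q_m(\cE)=q_m(\g)=q_m\big((\exp u_j(x+\gamma_j))_{j\le k}\big)+\sum_j\rho_mw_j(x+\gamma_j).$$
The left side is bounded, and the first term on the right is a polynomial in $x$ of degree $O_k(1)$. Differentiate in $x$ enough times to remove that term, and apply Lemma~\ref{lem:elim} to each rational coordinate. We find that the derivatives of $\rho_mw_j$ of some order $O_k(1)$ are bounded.

The kernel of $\rho_m$ on $\fk_j^m$ is $\fk_j^{m+1}$. Splitting the Taylor expansion at the origin, we can thus write $w_j\equiv w_j^\flat+w_j^\sharp$ modulo $\fk_j^{m+1}$. Here both terms take values in $\fk_j^m$ and have coefficients in $\F_j$, the first has degree $O_k(1)$, and the second is bounded. Multiplying $g_j$ by $\exp(-w_j^\sharp)$ gives \eqref{eq:degree} for $m+1$. This proves the claim.

Let $K_j=N_j\cap L$ and $K=\prod K_j$. This is a normal rational subgroup of $N$ contained in $L$. We have shown that $N/K$ has step at most $k-2$, and that each $g_j$ has degree $O_k(1)$ modulo $K_j$. We now choose
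$$\cE=\exp q_1(\g)\cdots\exp q_{k-2}(\g).$$
This changes $\g'$ by a bounded factor in $L$, so $\g'$ is still irrational. Each $q_m(\g)$ depends only on $\g$ modulo $K$, so it is a bounded regular map whose numerator has degree $O_k(1)$. Hence the standard part of $\cE$ is a polynomial map in $p=(x,\tau)$, of degree $O_k(1)$ modulo $K$. From now on $\cE=(\cE_j)_{j\le k}$ denotes this standard part.

\emph{Step 4: reduction to the PET estimate.}
By Lemma~\ref{lem:equi},
$$J\approx\int_{[0,1]^{d+1}}\int_{L/(L\cap\Gamma)}\prod_{j=1}^kF_j\big(x+\tau Tb_j,\,\cE_j(p)y_j\big)\,dy\,dp.$$
We disintegrate the inner integral over $y_1$. Let $Y=\{\ell\in L:\ell_1\in\Gamma_1\}/(L\cap\Gamma)$ be the fiber over the identity coset, with its invariant probability measure $\nu$. The group $H=\{\ell\in L:\ell_1=1\}$ acts on $Y$ and preserves $\nu$. Define a continuous function $\Psi$ on $[0,1]^{d+1}\times N_1/\Gamma_1$ by
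$$\Psi\big(p,\cE_1(p)\ell_1\Gamma_1\big)=\int_Y\prod_{j\ge2}F_j\big(x+\tau Tb_j,\,\cE_j(p)\ell_jy_j\big)\,d\nu(y)\qquad(\ell\in L).$$
It is infinitesimally close to a standard continuous function. Applying Lemma~\ref{lem:equi} again, now to $g_1$, we get
$$J\approx\iint F_1(x,y_1)\Psi(p,y_1)\,dy_1\,dp\approx\int_{[0,1]^{d+1}}\phi_1(x)\Psi(p,g_1(x)\Gamma_1)\,dp.$$

The function $\Psi$ is $K_1$-invariant, and it does not change if each $F_j$ with $j\ge2$ is averaged over $K_j$. To compute it we may therefore pass to the quotient by $K$, where the step and all degrees are $O_k(1)$.

Using a linear section of $\fl\to\fn_1$, lift $\cE_1(p)^{-1}g_1(x)$ to a polynomial map $\ell(p)\in L$. By Step~2, $H$ projects onto $N_j$ for each $j\ge2$. So we can likewise lift $\cE_j(p)\ell_j(p)$ to a polynomial map $\tilde u_j(p)\in H$. These maps have degree $O_k(1)$, and
$$\Psi(p,g_1(x)\Gamma_1)=\int_Y\prod_{j\ge2}F_j\big(x+\tau Tb_j,\,(\tilde u_j(p)y)_j\big)\,d\nu(y).$$
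Apply Lemma~\ref{lem:PET} with $X_j=(-Tb_j,1)$ and $W(x,\tau)=f_1^{x_0}(x)\,[0,1](\tau)$. Since $[W]^{(s)}_{X_2,\dots,X_k}\le[f_1^{x_0}]^{(s)}_{Tb_2,\dots,Tb_k}$, this gives \eqref{eq:patch}.
\end{proof}

\subsection{From small scales to the unit scale}\label{sec:all}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Let $f_1,\dots,f_k$ be bounded by $1$. For hyperintegers $n\ge0$, consider the standard numbers
$$e(n)=\sum_j\|E_nf_j\|_2^2,\qquad\Phi(n)=I_P(E_nf_1,\dots,E_nf_k).$$
For large $n$ we have $\Phi(n)\approx I_P(f_1,\dots,f_k)$, while $\Phi(0)=0$ if some $f_j$ is uniform. It suffices to show that $\Phi$ is constant.

We first prove that, for $n\le n'$,
\begin{equation}\label{eq:holder}
|\Phi(n')-\Phi(n)|\le C\big(e(n')-e(n)\big)^{4/3}.
\end{equation}
Write $E_{n'}f_j=E_nf_j+\delta_j$ and expand $\Phi(n')$. The terms with one or two factors $\delta_j$ vanish by Lemma~\ref{lem:two}. For the others we use that spherical averages map $L^{(d+1)/d}$ to $L^{d+1}$~\cite{Strichartz}. For functions supported in a fixed ball, this gives $|I_{\{v,v'\}}(f,f')|\le C\|f\|_{3/2}\|f'\|_{3/2}$. By H\"older's inequality, a term containing (say) $\delta_1,\delta_2,\delta_3$ is at most
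$$C\prod_{1\le i<j\le3}I_{\{v_i,v_j\}}\big(|\delta_i|^{3/2},|\delta_j|^{3/2}\big)^{1/3}\le C\prod_{j=1}^3\|\delta_j\|_{9/4}\le C\prod_{j=1}^3\|\delta_j\|_2^{8/9}.$$
As $\sum_j\|\delta_j\|_2^2=e(n')-e(n)$, this proves \eqref{eq:holder}.

Thus $\Phi=\psi\circ e$, where $\psi$ is H\"older continuous with exponent $4/3$ on the closure $S\subset\R$ of the range of $e$. We will show that $\psi(\alpha)=\psi(\beta)$ for every bounded component $(\alpha,\beta)$ of $\R\setminus S$. Extending $\psi$ by constants then gives a function on an interval which is H\"older continuous with exponent $4/3$, and so is constant.

Fix such a gap. It divides the hyperintegers into the sets $\mathcal I=\{n:e(n)\le\alpha\}$ and $\mathcal J=\{n:e(n)\ge\beta\}$, and by \eqref{eq:succ} all elements of $\mathcal J$ are unlimited. Let $f_j^-$ and $f_j^+$ be the $L^2$-limits of $E_nf_j$ as $n$ increases in $\mathcal I$ and decreases in $\mathcal J$, respectively. The values of $I_P$ on these two tuples are $\psi(\alpha)$ and $\psi(\beta)$. All the $f_j^\pm$ are $\cZ_n$-measurable for every $n\in\mathcal J$, and $E_n(f_j^+-f_j^-)=0$ for every $n\in\mathcal I$.

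Suppose $\psi(\alpha)\ne\psi(\beta)$. By telescoping and relabeling, $I_P$ is non-zero on a tuple whose first entry is $f=(f_1^+-f_1^-)/2$ and whose other entries are among the $f_j^\pm$. Fix an internal representative of $f$. Lemma~\ref{lem:main} gives a standard $c>0$ such that $\cN_n(f)>c$ for all $n\in\mathcal J$. On the other hand, Lemmas~\ref{lem:local} and~\ref{lem:concat} give $\cN_n(f)\approx0$ for all $n\in\mathcal I$. So $\mathcal J=\{n:\cN_n(f)>c\}$ is internal, and it has a least element $n$. Then $e(n-1)\le\alpha<\beta\le e(n)$, which contradicts \eqref{eq:succ}.
\end{proof}

\subsection{Continuity properties of the counting function}\label{sec:cont}

Theorem~\ref{thm:control} lets us replace each $f_j$ by $E_0f_j$, and then approximate it in $L^1$ by a sum of nilsequences with continuous cutoffs. By multilinearity, it suffices to understand $I_P$ on functions
\begin{equation}\label{eq:form}
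f_j(z)=F_j(z,g_j(z)\Gamma_j),
\end{equation}
with $F_j$ standard, continuous and compactly supported. This is a matter of linear relations among polynomials. Fix a component $O$ of $\Od$. For a tuple $w=(w_j)$ of real polynomials on $\R^d$, put
$$S_tw(x,T)=\sum_jw_j(x+tTv_j),\qquad(x,T)\in\R^d\times O.$$

\begin{lem}[Polynomial relations]\label{lem:rel}
$(a)$ If all $v_j$ have the same length, then the kernel of $S_t$ does not depend on $t>0$.

$(b)$ If $P$ satisfies condition $(i)$ of Theorem~\ref{thm:indep} and $S_1w$ is constant, then every $w_j$ is constant. If $P$ does not satisfy it, then $S_1w=0$ for some non-zero tuple of linear forms.
\end{lem}

\begin{proof}
$(a)$ The expansion of a plane wave in spherical harmonics has the form
$$e^{y\cdot\xi}=\sum_{l\ge0}B_l(\|y\|^2\|\xi\|^2)\,Y_l(y,\xi).$$
Here $Y_l$ is a polynomial, harmonic and homogeneous of degree $l$ in $y$, and $B_l$ is a power series with $B_l(0)\ne0$. If $\rho$ is the common length of the $v_j$, Taylor's formula gives
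$$S_tw=\sum_lt^lB_l(t^2\rho^2\nabla^2)\sum_jY_l(Tv_j,\nabla)w_j(x).$$
As functions of $T$, the terms with different $l$ belong to inequivalent representations of the rotation group, so they are orthogonal on $O$. Each operator $B_l(t^2\rho^2\nabla^2)$ is injective on polynomials. Hence $S_tw=0$ if and only if $\sum_jY_l(Tv_j,\nabla)w_j=0$ for all $l$ and $T\in O$, and this condition does not involve $t$.

$(b)$ Suppose $S_1w$ is constant and some $w_j$ is not. Differentiating in $x$, we may assume that the $w_j$ are affine, with gradients $\xi_j$ not all zero. Then $\sum\xi_j=0$, and $\sum\xi_j\cdot Tv_j$ is constant on $O$; by averaging, it is zero. If $k=2$ this is impossible. If $d\ge3$, then $O$ spans all matrices, so $\sum\xi_j\otimes v_j=0$ and $P$ is affinely dependent.

Conversely, an affine dependence $\sum c_j=0$, $\sum c_jv_j=0$ gives the relation $w_j(z)=c_j\,e_1\cdot z$. For three points in $\C$ these equations have a non-zero complex solution. We then take $w_j(z)=\operatorname{Re}(c_jz)$ for rotations and $w_j(z)=\operatorname{Re}(c_j\overline z)$ for reflections.
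\end{proof}

\begin{lem}[Equicontinuity]\label{lem:equicont}
If $P$ is spherical, then for every standard $\varepsilon>0$ there is a standard $\delta>0$ such that $|I_{tP}(A)-I_P(A)|\le\varepsilon R^d$ whenever $|t-1|\le\delta$, $R\ge1$ and $A\subseteq Q(0,R)$.
\end{lem}

\begin{proof}
Split the first argument of $I_P$ into its restrictions to $O(R^d)$ unit cubes; for each cube, only a bounded neighborhood matters in the other arguments. So it suffices to show that $I_{tP}(f_1,\dots,f_k)\approx I_P(f_1,\dots,f_k)$ when $t\approx1$. By rescaling, Theorem~\ref{thm:control} applies to $tP$ as well, and we may assume \eqref{eq:form}. Center the sphere at the origin. We treat each component $O$ separately, and put
$$\g_t(x,T)=\big(g_j(x+tTv_j)\big)_{j\le k}\in N:=\textstyle\prod_jN_j.$$
Multiplying the $g_j$ on the right by lattice elements, we make $\g_1$ limited at a standard point.

We now factorize $\g_1$ while keeping its product form. Suppose it takes values in a rational subgroup $L$ (initially $L=N$) and is not irrational there, so that $\eta\circ\g_1$ is bounded for some non-zero character $\eta$ of $L$. Let $V$ be the standard finite-dimensional space of tuples of polynomials $u_j:\R^d\to\fn_j$, of degree at most $\max_j\deg g_j$, such that $(u_j(x+Tv_j))_j\in\fl$ for all $(x,T)$. The linear map which sends $u\in V$ to the function $\eta((u_j(x+Tv_j))_j)$ has a standard right inverse on its image. As $(\log g_j)_j\in V$, there is a bounded $u\in V$ with the same image. Replace $g_j$ by $\exp(-u_j)g_j$, absorbing the bounded factor into $F_j$. The new $\g_1$ takes values in $\ker\eta$. After finitely many such steps, $\g_1$ is irrational in some $L$.

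Apply Lemma~\ref{lem:rel}$(a)$ to each linear form vanishing on $\fl$. It shows that $\g_t$ also takes values in $L$. Next, extend a character $\eta$ of $L$ linearly to $\fn$. Then $\eta\circ\g_t=S_tw$, where $w_j=\eta(\log g_j)$. On tuples of a given degree, the maps $w\mapsto S_tw$ modulo constants depend continuously on $t$ and have a common kernel. For $t\approx1$, it follows that $S_tw$ is bounded modulo constants if and only if $S_1w$ is. Hence $\g_t$ is irrational in $L$ too. By Lemma~\ref{lem:equi}, the contributions of $O$ to both counts are infinitesimally close to
$$\int_{\R^d}\int_O\int_{L/(L\cap\Gamma)}\prod_jF_j(x+Tv_j,y_j)\,dy\,d\mu(T)\,dx.\qedhere$$
\end{proof}

\begin{lem}[Weak$^*$ continuity]\label{lem:weak}
In Theorem~\ref{thm:indep}, $(i)$ implies $(ii)$.
\end{lem}

\begin{proof}
For internal $f$, let $f^\circ$ be the standard bounded function with $\int f^\circ\varphi\approx\int f\varphi$ for all standard continuous $\varphi$. We must show that $I_P(f_1,\dots,f_k)\approx I_P(f_1^\circ,\dots,f_k^\circ)$. The map $f\mapsto f^\circ$ is a contraction in $L^1$ and annihilates uniform functions. So we may assume \eqref{eq:form}, with each $g_j$ irrational. Lemma~\ref{lem:equi} then gives $f_j^\circ(z)=\int F_j(z,y)\,dy$.

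By Lemma~\ref{lem:rel}$(b)$ and finite-dimensionality, if $S_1w$ is bounded modulo constants then so is each $w_j$. Thus $\g_1$ is irrational in $\prod N_j$ on each component $O$, and Lemma~\ref{lem:equi} gives the result.
\end{proof}

\subsection{Results on the independence density}\label{sec:results}

From here on all objects are standard. We use three elementary facts from \cite[Section~2]{CS}, whose proofs apply unchanged to finite families. Let $\m_R(\cF)$ be the supremum of the densities in $Q(0,R)$ of its subsets avoiding $\cF$, and let $\diam\cF$ be the largest diameter of a member of $\cF$.
\begin{itemize}
\item[(F1)] $\m(\cF)\le\m_R(\cF)\le(1+\diam\cF/R)^d\,\m(\cF)$.
\item[(F2)] If $I_P(A)=0$, then $A$ avoids $P$ after the removal of a null set.
\item[(F3)] $\m(\cF,P)\ge\m(\cF)\,\m(P)$.
\end{itemize}

We also need multiple recurrence. Let $U_1,\dots,U_k$ be commuting invertible transformations preserving a probability measure $\nu$, and let $\nu(B)>0$. The averages of $\nu(\bigcap_jU_j^{-m}B)$ over $m\in[1,M]$ have a positive lower limit, by Furstenberg and Katznelson~\cite{FK}. By Austin~\cite{Austin}, they converge to one and the same limit along all sequences of intervals of growing length. Hence, for some $c>0$, the integers $m\ge1$ with $\nu(\bigcap_jU_j^{-m}B)\ge c$ have bounded gaps.

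\begin{proof}[Proof of Theorem~\ref{thm:large}]
Clearly $(iii)$ implies $(ii)$, and Graham's theorem~\cite{Graham} says that $(ii)$ implies $(i)$. Suppose that $P$ is spherical and $(iii)$ fails. By (F1) there are $\alpha>0$ and sets $A_n\subseteq Q(0,R_n)$ of density at least $\alpha$, with $R_n\to\infty$, such that $A_n$ avoids $t_1P,\dots,t_nP$.

Choose $x\in Q(0,R_n)$ and $T\in\Od$ uniformly at random, and consider the random set
$$\Big\{(m_1,\dots,m_k)\in\Z^k:\ x+T\textstyle\sum_jm_jv_j\in A_n\Big\}.$$
Along a subsequence, its law converges to a measure $\nu$ on $\{0,1\}^{\Z^k}$ which is invariant under the coordinate shifts $U_j$. The event $B$ that the set contains the origin has $\nu(B)\ge\alpha$, and
$$\nu\Big(\bigcap_jU_j^{-m}B\Big)=\lim_nR_n^{-d}I_{mP}(A_n).$$
So there is $c>0$ such that this limit is at least $c$ for a set of integers $m$ with bounded gaps.

Take $\delta$ from Lemma~\ref{lem:equicont} with $\varepsilon=c/2$. As the sequence $(t_i)$ is unbounded, there are an index $i$ and such an integer $m$ with $|t_i/m-1|\le\delta$. Applying the lemma to $A_n/m$ and rescaling gives
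$$I_{t_iP}(A_n)\ge I_{mP}(A_n)-cR_n^d/2>0$$
for large $n$ in the subsequence. This contradicts the choice of $A_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Lemma~\ref{lem:weak} shows that $(i)$ implies $(ii)$. Assume $(ii)$. We prove that
\begin{equation}\label{eq:unif}
\m(\cF_i,P)\to\beta\,\m(P)\quad\text{whenever }\diam\cF_i\to0\text{ and }\m(\cF_i)\to\beta.
\end{equation}
By dilation invariance this gives $(iii)$, and by induction on $n$ it gives the last assertion of the theorem. The argument is a weak$^*$ version of those in \cite{Bukh,CS}.

The lower bound in \eqref{eq:unif} is (F3). For the upper bound, fix $R$ and choose $A_i\subseteq Q(0,R)$ avoiding $\cF_i$ and $P$, of density at least $\m(\cF_i,P)-1/i$. Let $f$ be any weak$^*$ limit point of these sets. Applying (F1) in subcubes gives $0\le f\le\beta$ almost everywhere. By $(ii)$ we have $I_P(f)=0$, so $I_P$ vanishes on the set $\{f>0\}$. By (F2) this set has density at most $\m_R(P)$. Therefore $\limsup\m(\cF_i,P)\le\beta\,\m_R(P)$, and we let $R\to\infty$.

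Finally, suppose $(i)$ fails; we show that $(iii)$ fails too. By Lemma~\ref{lem:rel}$(b)$, for each sign there are vectors $\xi_1^\pm,\dots,\xi_k^\pm$, not all zero, with
$$\sum_j\xi_j^\pm\cdot(x+tTv_j)=0\quad\text{for all $x$, all $t$ and all $T$ with }\det T=\pm1.$$
Color the cells of a fine cubic grid periodically, with finitely many colors, so that the points of any copy of $P$ receive distinct colors. Choose a vector $s_\kappa$ for each color $\kappa$ so that $\sum_j\xi_j^\pm\cdot s_{\kappa_j}\notin\Z$ whenever $\kappa_1,\dots,\kappa_k$ are distinct; almost every choice works. Take $\varepsilon>0$ such that all these sums are at distance more than $k\varepsilon$ from $\Z$, and put
$$B=\{z\in\R^d:\ \operatorname{dist}(\xi_j^\pm\cdot z,\Z)\le\varepsilon\text{ for all $j$ and both signs}\}.$$
For $\varepsilon$ outside a countable set, this Bohr set has a density $\beta>0$, and it is squeezed between trigonometric polynomials whose means are arbitrarily close to $\beta$.

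Fix $\eta>0$ with $(1+\eta)(1-1/k)<1$. Let $V$ be a large cubic piece of a sufficiently fine lattice. The average of any fixed non-constant exponential over a congruent copy of $V$ is then uniformly small. So we can choose $V$ such that each of its copies has at most $(1+\eta)\beta|V|$ points in $B$. Let $\cF$ be the family of subsets of $V$ with more points than this. Then $B$ avoids $\cF$, and averaging over translates of $V$ gives $\m(\cF)\le(1+\eta)\beta$.

Dilate the colored grid by $t$. In each cell of color $\kappa$, keep the points of $B+s_\kappa$ which are at distance more than $\diam V$ from the boundary. The resulting set avoids $\cF$. It also avoids $tP$, since a copy would force some $\sum_j\xi_j^\pm\cdot s_{\kappa_j}$ to lie within $k\varepsilon$ of $\Z$. Its density tends to $\beta$ as $t\to\infty$. Averaging over translates of $P$ gives $\m(P)\le1-1/k$, and so
$$\liminf_{t\to\infty}\m(\cF,tP)\ge\beta>\m(\cF)\,\m(P).\qedhere$$
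\end{proof}

\section{Concluding remarks and open problems}\label{sec:final}

Our proofs are qualitative and give no rate in Theorems~\ref{thm:large} or~\ref{thm:control}. For the configurations in Theorem~\ref{thm:indep}, the density $\m(t_1P,\dots,t_nP)$ decays exponentially in $n$ when the scales are well separated. We do not know whether this is true for all spherical $P$, even for a triangle or a square in the plane. Our counterexample to asymptotic independence forbids a finite family at the small scale. It remains open whether \eqref{eq:indep} can fail for planar triangles when a single configuration is forbidden at each scale.

By Theorem~\ref{thm:large}, in every finite measurable coloring of $\R^d$ one color class contains all large dilates of each spherical configuration. This is a different matter from the Ramsey property for arbitrary colorings in high dimension, for which a classification is given in~\cite{OpenAI}.

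We have not treated sets on the sphere $\mathbb S^d$. A Counting Lemma for $d+1$ linearly independent points is also conjectured there~\cite{CS}, but a polynomial relation shows that it fails in every dimension. For a positive integer $\lambda$, let
$$A_\lambda=\big\{x\in\mathbb S^d:\ \lambda x_1^2\bmod1\in\big(0,\tfrac1{d+1}\big)\big\}.$$
The values of $\lambda x_1^2$ on an orthonormal basis add up to $\lambda$, so $A_\lambda$ contains no such basis. Yet $A_\lambda$ converges weak$^*$ to the constant $1/(d+1)$ as $\lambda\to\infty$. It would be interesting to know whether polynomial relations are the only obstruction on the sphere, as they are in $\R^d$.

\begin{thebibliography}{99}
\small
\bibitem{AGH} {\sc L.~Auslander, L.~Green, and F.~Hahn}, {\em Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton University Press, 1963.
\bibitem{Austin} {\sc T.~Austin}, {\em On the norm convergence of non-conventional ergodic averages}, Ergodic Theory Dynam. Systems, 30 (2010), pp.~321--338.
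\bibitem{Bergelson} {\sc V.~Bergelson}, {\em Weakly mixing PET}, Ergodic Theory Dynam. Systems, 7 (1987), pp.~337--349.
\bibitem{Bourgain} {\sc J.~Bourgain}, {\em A Szemer\'edi type theorem for sets of positive density in $\mathbf R^k$}, Israel J. Math., 54 (1986), pp.~307--316.
\bibitem{Bukh} {\sc B.~Bukh}, {\em Measurable sets with excluded distances}, Geom. Funct. Anal., 18 (2008), pp.~668--697.
\bibitem{CS} {\sc D.~Castro-Silva}, {\em Geometrical sets with forbidden configurations}, Forum Math. Sigma, 11 (2023), e44; arXiv:2102.10018.
\bibitem{DK} {\sc P.~Durcik and V.~Kova\v{c}}, {\em Boxes, extended boxes and sets of positive upper density in the Euclidean space}, Math. Proc. Cambridge Philos. Soc., 171 (2021), pp.~481--501.
\bibitem{FK} {\sc H.~Furstenberg and Y.~Katznelson}, {\em An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math., 34 (1978), pp.~275--291.
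\bibitem{FKW} {\sc H.~Furstenberg, Y.~Katznelson, and B.~Weiss}, {\em Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey theory, Springer, 1990, pp.~184--198.
\bibitem{Graham} {\sc R.~L. Graham}, {\em Recent trends in Euclidean Ramsey theory}, Discrete Math., 136 (1994), pp.~119--127.
\bibitem{GT} {\sc B.~Green and T.~Tao}, {\em The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math., 175 (2012), pp.~465--540.
\bibitem{GTZ11} {\sc B.~Green, T.~Tao, and T.~Ziegler}, {\em An inverse theorem for the Gowers $U^4$-norm}, Glasg. Math. J., 53 (2011), pp.~1--50.
\bibitem{GTZ12} {\sc B.~Green, T.~Tao, and T.~Ziegler}, {\em An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math., 176 (2012), pp.~1231--1372.
\bibitem{KS} {\sc V.~Kova\v{c} and A.~A. Santos Sep\v{c}i\'c}, {\em Near-optimal density theorems for large dilates of large point configurations}, arXiv:2604.18544 (2026).
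\bibitem{KSS} {\sc B.~Kra, N.~A. Shah, and W.~Sun}, {\em Equidistribution of dilated curves on nilmanifolds}, J. Lond. Math. Soc., 98 (2018), pp.~708--732.
\bibitem{Leibman} {\sc A.~Leibman}, {\em Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal., 8 (1998), pp.~853--931.
\bibitem{LM18} {\sc N.~Lyall and \'A.~Magyar}, {\em Product of simplices and sets of positive upper density in $\R^d$}, Math. Proc. Cambridge Philos. Soc., 165 (2018), pp.~25--51.
\bibitem{LM22} {\sc N.~Lyall and \'A.~Magyar}, {\em Weak hypergraph regularity and applications to geometric Ramsey theory}, Trans. Amer. Math. Soc. Ser. B, 9 (2022), pp.~160--207.
\bibitem{LMP} {\sc N.~Lyall, \'A.~Magyar, and H.~Parshall}, {\em Spherical configurations over finite fields}, Amer. J. Math., 142 (2020), pp.~373--404.
\bibitem{OpenAI} {\sc OpenAI}, {\em A classification of finite Euclidean Ramsey configurations}, preprint (2026), \texttt{github.com/openai/math}.
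\bibitem{Shah} {\sc N.~A. Shah}, {\em Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J., 75 (1994), pp.~711--732.
\bibitem{Strichartz} {\sc R.~S. Strichartz}, {\em Convolutions with kernels having singularities on a sphere}, Trans. Amer. Math. Soc., 148 (1970), pp.~461--471.
\bibitem{Tao} {\sc T.~Tao}, {\em An inverse theorem for the continuous Gowers uniformity norm}, blog post (2015).
\bibitem{TZ} {\sc T.~Tao and T.~Ziegler}, {\em Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal., (2016), Paper No.~13.
\bibitem{Ziegler} {\sc T.~Ziegler}, {\em Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$}, J. Anal. Math., 99 (2006), pp.~249--266.
\end{thebibliography}

\end{document}
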